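# Near-optimal weighted matching and vertex cover below factor two in $O(\log n/\log^2\log n)$ rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

Davies-Peck recently gave randomized $(2+\varepsilon)$-approximations for unweighted maximum matching and weighted minimum vertex cover in $O(\log n/\log^2\log n)$ rounds of the LOCAL model. We pass the factor 2 for both problems within the same round bound.

For every fixed $\varepsilon>0$, we compute a $(1+\varepsilon)$-approximate maximum **weight** matching. For weighted vertex cover we obtain ratio $2-e^{-(\ln\ln n)^2}$, and $\Theta(\log n/\log^2\log n)$ is the exact complexity of this ratio. Both algorithms succeed with high probability. The best previous bounds for $(1+\varepsilon)$-approximate weighted matching and for 2-approximate vertex cover were $O(\log n)$. We also make the $(2+\varepsilon)$-approximation of vertex cover deterministic.

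## 1. Introduction

We work in the LOCAL model. The $n$ nodes of a graph $G=(V,E)$ know $n$, have distinct $O(\log n)$-bit identifiers, and exchange unbounded messages with their neighbors in synchronous rounds. Weights are arbitrary nonnegative numbers. We write $\Delta$ for the maximum degree and $B(v,s)$ for the ball of radius $s$ around $v$, and we set

$$T(n)=\frac{\ln n}{(\ln\ln n)^2}.$$

Throughout, $n$ is sufficiently large. Smaller instances can be solved exactly in $O(1)$ rounds.

### 1.1 Best previous results

Davies-Peck [1] proved two randomized bounds.

* A $(2+\varepsilon)$-approximate maximum cardinality matching can be found in $O(T(n))$ rounds. The failure probability is $\varepsilon^{-1}\exp(-\Omega(\log^{1-\gamma}n))$, for any fixed $\gamma>0$.
* A $(2+\varepsilon)$-approximate minimum weight vertex cover can be found with high probability in $O\big(T(n)(1+\log(1/\varepsilon)/\log\log n)\big)$ rounds.

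That paper asks whether the speedup extends to $(1+\varepsilon)$-approximate matching and to $(2+\varepsilon)$-approximate weighted matching.

The table lists the best previous bounds known to me for the stronger guarantees, as functions of $n$ and for fixed $\varepsilon$. The entries $O(\log n/\log\log n)$ come from bounds of the form $O(\log\Delta/\log\log\Delta)$.

| Problem | Previous bound | This paper |
|---|---|---|
| Unweighted matching, ratio $1+\varepsilon$ | $O(\log n/\log\log n)$ [2] | $O(T(n))$ |
| Weighted matching, ratio $2+\varepsilon$ | $O(\log n/\log\log n)$ [2] | $O(T(n))$ |
| Weighted matching, ratio $1+\varepsilon$ | $O(\log n)$ [3]; see also [4, 5] | $O(T(n))$ |
| Weighted vertex cover, ratio $2+\varepsilon$, deterministic | $O(\log n/\log\log n)$ [6, 7] | $O(T(n))$ |
| Weighted vertex cover, ratio $2$ | $O(\log n)$ [7, 8] | $O(T(n))$ |
| Weighted vertex cover, ratio $2-e^{-(\ln\ln n)^2}$ | $O(\log n)$ [5] | $\Theta(T(n))$ |

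Kuhn, Moscibroda and Wattenhofer [9] showed that any constant approximation of either problem needs $\Omega\big(\min\{\sqrt{\log n/\log\log n},\ \log\Delta/\log\log\Delta\}\big)$ rounds.

### 1.2 New results

**Theorem 1 (weighted matching).** Let $1/\ln n\le\varepsilon\le1/2$. There is a randomized algorithm that runs in $O(\varepsilon^{-4}\log(1/\varepsilon)\,T(n))$ rounds and always outputs a matching. With probability $1-e^{-\Omega(\ln^2n)}$, its weight is at least $1-\varepsilon$ times the maximum.

This answers both questions of [1] stated above.

**Theorem 2 (vertex cover below 2).** Let $e^{-(\ln\ln n)^2}\le\delta\le2^{-10}$.

1. There is a randomized algorithm that runs in $O(\ln n/\ln(1/\delta))$ rounds and always outputs a vertex cover. Its expected weight is at most $2-\delta$ times the minimum. If $\delta\le(\ln n)^{-4}$, the ratio $2-\delta$ also holds with probability $1-e^{-\Omega(\ln^2n)}$.
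2. Achieving ratio $2-\delta$, either in expectation or with probability at least $1-1/n$, requires $\Omega(\ln n/\ln(1/\delta))$ rounds, even on unweighted graphs.

In particular, ratio $2-e^{-(\ln\ln n)^2}$ has randomized complexity $\Theta(T(n))$.

**Theorem 3 (deterministic vertex cover).** For every $0<\varepsilon\le1$, a $(2+\varepsilon)$-approximate minimum weight vertex cover can be computed deterministically in $O\big(T(n)+(\ln n)^{0.08}\ln(1/\varepsilon)\big)$ rounds. This is $O(T(n))$ whenever $\varepsilon\ge e^{-(\ln n)^{0.9}}$.

The upper bounds are the contribution. The lower bound in Theorem 2 is a standard high-girth argument, included to establish tightness.

I do not lower the $O(T(n))$ round bound of [1] for a fixed ratio $2+\varepsilon$. The gap between that bound and [9] remains open; see also [10, Problem 3]. The improvements are in approximation ratio, weights, success probability, dependence on $\varepsilon$ for vertex cover, and determinism.

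### 1.3 Methods and credit

All three upper bounds rest on a deterministic packing algorithm for hypergraphs (Section 2). From [1] I take the idea of working at many radii at once, trading a cluster's radius against the number of clusters a node deals with. The random decomposition of [1] is replaced here by the family of *all* small balls. Each node learns how to divide its capacity among them.

The analysis combines ball growing [11] with the multiplicative-weights potential [12]. Updates by a polylogarithmic factor appear in [2, 6, 7].

Section 3 uses short augmentations [3, 13], treated as hyperedges as in [4]. Section 4 shows that a primal-dual cover of ratio close to 2 contains almost all of an optimal cover. It then improves that cover inside Linial–Saks clusters [14].

## 2. Deterministic almost-maximal packing

In this section the communication graph is an $n$-node graph $\Gamma$, and all balls are taken in $\Gamma$. Let $\mathcal E$ be a family of nonempty cliques of $\Gamma$, called hyperedges, each of size at most $\rho$. Every node $v$ knows the hyperedges containing it and a capacity $b_v\ge0$.

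For $x:\mathcal E\to\mathbb R_{\ge0}$, the *load* of $v$ is $x(v)=\sum_{e\ni v}x_e$. We call $x$ a *packing* if $x(v)\le b_v$ for all $v$. A packing is *$\eta$-maximal* if every hyperedge contains a node $v$ with $x(v)\ge(1-\eta)b_v$.

Fix an integer $K\ge2$. Call $A\ge0$ a *growth bound* if every node $u$ has some $s\in\{1,\dots,K\}$ with

$$|B(u,s+1)|\le e^{A/s}\,|B(u,s-1)|. \tag{1}$$

**Lemma 4.** Both $2\ln n/\ln K$ and $2\ln(\Delta(\Gamma)+1)$ are growth bounds.

*Proof.* By telescoping,

$$\sum_{s=1}^K\ln\frac{|B(u,s+1)|}{|B(u,s-1)|}\le2\ln n .$$

If (1) failed for every $s$ with $A=2\ln n/\ln K$, this sum would exceed $A\sum_{s\le K}1/s>2\ln n$. For the second bound, take $s=1$. ∎

**Proposition 5.** Suppose the nodes know $K$, $\rho$ and a growth bound $A$. For $0<\eta\le1/2$, an $\eta$-maximal packing can be computed deterministically in

$$O\!\left(\frac{\rho}{\ln K}\Big(A+K^4\ln\frac\rho\eta\Big)\right)$$

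rounds.

### The algorithm

Each node $v$ first learns $B(v,K)$. For each scale $s\in\{1,\dots,K\}$ and each center $c\in B(v,s)$, it keeps a multiplier $m_v^s(c)$, initially 1. Write $Z_v^s=\sum_{c\in B(v,s)}m_v^s(c)$. Initially $x=0$.

The algorithm runs $L$ *epochs* of $2K$ rounds each, where $L$ is the least integer with

$$LK>\frac{2\rho}{\ln K}\Big(A+K^4\ln\frac\rho\eta\Big). \tag{2}$$

At the start of an epoch, each node records its residual capacity $r_v=b_v-x(v)$. This recorded value stays fixed during the epoch. Multipliers are never reset.

Within an epoch, all scales run in parallel. Scale $s$ performs $\lfloor K/s\rfloor$ consecutive *iterations* of the following $2s$-round procedure.

1. Each node $v$ sends every $c\in B(v,s)$ its list of hyperedges and the *offer*
$$o_v(c)=\frac{r_v}{K^2}\cdot\frac{m_v^s(c)}{Z_v^s}.$$
2. Each center $c$ computes a packing $y^c$ of the hyperedges contained in $B(c,s)$, using the offers as capacities. It takes these hyperedges in a fixed order and raises each as far as possible. Say that $c$ *exhausts* $v$ if $y^c(v)=o_v(c)$. Every hyperedge contained in $B(c,s)$ then has a node exhausted by $c$.
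3. Each center $c$ sends $y^c$ to $B(c,s)$, and $y^c$ is added to $x$. Each node $v$ multiplies $m_v^s(c)$ by $K$ for every center $c$ that exhausted it.

### Proof of Proposition 5

The algorithm uses $O(K+LK)$ rounds, which is within the stated bound.

*Feasibility.* An epoch contains at most $K^2$ iterations over all scales. Each adds at most $r_v/K^2$ to the load of $v$. Hence $x$ remains a packing.

*Unsaturated nodes have small multipliers.* For a node $v$ and an iteration at scale $s$, let

$$\phi=\frac1{Z_v^s}\sum_{c\text{ exhausts }v}m_v^s(c),$$

evaluated before the update. The iteration adds at least $\phi r_v/K^2$ to the load of $v$. It multiplies $Z_v^s$ by $1+(K-1)\phi\le e^{K\phi}$.

An epoch therefore multiplies the residual capacity of $v$ by at most $1-\sum\phi/K^2\le\exp(-\sum\phi/K^2)$, where the sum is over that epoch's iterations. Let $\Phi_v$ be the sum of $\phi$ over all iterations of all epochs. The final residual capacity is at most $b_ve^{-\Phi_v/K^2}$.

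Suppose $v$ ends with $x(v)<(1-\eta)b_v$. Then $b_v>0$ and $\Phi_v<K^2\ln(1/\eta)$. So at the end, for every $s$,

$$Z_v^s\le|B(v,s)|\,e^{K\Phi_v}\le|B(v,s)|\,\eta^{-K^3}. \tag{3}$$

*Every hyperedge forces large multipliers.* Suppose, for a contradiction, that every node $v$ of some hyperedge $e$ ends with $x(v)<(1-\eta)b_v$. Pick $u\in e$ and a scale $s$ satisfying (1). Since $e$ is a clique,

$$B(u,s-1)\subseteq B(v,s)\subseteq B(u,s+1)\qquad\text{for all }v\in e.$$

Scale $s$ performs $t=L\lfloor K/s\rfloor\ge LK/(2s)$ iterations in total.

For each $c\in B(u,s-1)$ we have $e\subseteq B(c,s)$, so $c$ exhausts a node of $e$ in each of these iterations. Some $v\in e$ therefore ends with $m_v^s(c)\ge K^{t/\rho}$. Summing over $c$ and applying (3),

$$|B(u,s-1)|\,K^{t/\rho}\le\sum_{v\in e}Z_v^s\le\rho\,|B(u,s+1)|\,\eta^{-K^3}.$$

Take logarithms and use (1):

$$\frac{LK}{2s\rho}\ln K\le\frac As+K^3\ln\frac\rho\eta .$$

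Since $s\le K$, this contradicts (2). ∎

Choosing $K=\lceil(\ln n)^{1/50}\rceil$ and $A=2\ln n/\ln K$ gives the form we will use.

**Corollary 6.** For $0<\eta\le1/2$, an $\eta$-maximal packing can be computed deterministically in $O\big(\rho\,(T(n)+(\ln n)^{0.08}\ln(\rho/\eta))\big)$ rounds.

### Proof of Theorem 3

Apply Corollary 6 with $\Gamma=G$, $\mathcal E=E$ and $b_v=w(v)$. The set

$$C=\{v: x(v)\ge(1-\eta)w(v)\} \tag{4}$$

is a vertex cover. Let $C^*$ be a minimum weight cover. Every edge meets $C^*$, so

$$\sum_ex_e\le\sum_{v\in C^*}x(v)\le w(C^*),\qquad\text{and hence}\qquad w(C)\le\frac{2\sum_ex_e}{1-\eta}\le\frac{2\,w(C^*)}{1-\eta}. \tag{5}$$

Take $\eta=\varepsilon/4$. ∎

## 3. Weighted matching

Let $W$ be the maximum weight of a matching in $G$. Fix an integer $k\ge2$ with $k=O(\ln n)$, and put $\rho=6k$.

Given a matching $M$, a *patch* is a set $P$ of at most $\rho$ vertices such that $G[P]$ is connected and no edge of $M$ has exactly one endpoint in $P$. To *apply* $P$ is to replace the edges of $M$ inside $P$ by a maximum weight matching of $G[P]$. The increase in weight is the *gain* $g(P)\ge0$. Disjoint patches can be applied simultaneously, and their gains add.

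**Lemma 7.** For every matching $M$, some family of disjoint patches has total gain at least $(1-1/k)W-w(M)$.

*Proof.* Let $M^*$ be a maximum weight matching. Each component of $M\cup M^*$ is a path or a cycle. In each component, list the edges of $M^*$ in order. Divide them into consecutive groups of $k$, leaving a remainder of fewer than $k$. Delete a lightest edge from each full group. The remaining matching $M'\subseteq M^*$ has weight at least $(1-1/k)W$.

An edge of $M\cap M^*$ is a component by itself and is not deleted. Thus every deleted edge is absent from $M\cup M'$.

A component of $M\cup M'$ contains at most $3(k-1)$ edges of $M'$: the end of one group, possibly the remainder, and the start of a group. At most two of its vertices are not covered by $M'$, so it has at most $6k$ vertices. The vertex sets of these components are therefore disjoint patches. Their total gain is at least $w(M')-w(M)$. ∎

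**Lemma 8.** Given $M$, in $O(\rho^2T(n))$ rounds one can apply a random family of disjoint patches whose expected total gain is at least

$$\frac{(1-1/k)W-w(M)}{32\rho^2}.$$

*Proof.* Let $\Gamma$ join all pairs of vertices at distance at most $\rho$ in $G$. Patches are cliques of $\Gamma$, and one round of $\Gamma$ takes $\rho$ rounds of $G$. Each node learns its patches and their gains in $O(\rho)$ rounds. Ignore patches of gain zero.

*Fractional step.* Put $P$ in class $i\in\mathbb Z$ if $2^i\le g(P)<2^{i+1}$, and set $a(P)=2^i$. For each class separately, compute a $\frac12$-maximal packing with unit capacities, using Corollary 6. All classes run in parallel, and a node makes offers only in classes where it has a patch. This takes $O(\rho^2T(n))$ rounds of $G$.

Let $x_P\le1$ be the value of $P$ in the packing for its class, and let $X=\sum_Pa(P)x_P$.

Take the family from Lemma 7, and let $n_i$ be its number of class-$i$ patches. These patches are disjoint, and each contains a node whose class-$i$ load is at least $1/2$. The total class-$i$ load is at most $\rho\sum_{P\in\text{class }i}x_P$. Hence $n_i\le2\rho\sum_{P\in\text{class }i}x_P$, and

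$$(1-1/k)W-w(M)\le\sum_i2^{i+1}n_i\le4\rho X. \tag{6}$$

*Rounding step.* Let $p=1/(4\rho)$. Mark each patch $P$ independently with probability $px_P$; its node of smallest identifier tosses the coin. Discard a marked patch $P$ if it meets another marked patch $P'$ with $a(P')\ge a(P)$. The surviving patches are disjoint. Apply them, in $O(\rho)$ rounds.

The expected $a$-value of the marked patches is $pX$. Each node has load at most 1 in each class, so for every $v$ and $P'$,

$$\sum_{P\ni v,\ a(P)\le a(P')}a(P)x_P\le a(P')\big(1+\tfrac12+\tfrac14+\cdots\big)=2a(P').$$

By a union bound over conflicting pairs, the expected $a$-value discarded is at most

$$\sum_{P'}px_{P'}\sum_{v\in P'}2p\,a(P')\le2\rho p^2X=\frac{pX}2 .$$

Since $g\ge a$, the expected gain is at least $pX/2=X/(8\rho)$. Combine this with (6). ∎

**Proposition 9.** A matching of expected weight at least $(1-2/k)W$ can be computed in $O(k^4\log k\cdot T(n))$ rounds.

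*Proof.* Start from $M_0=\emptyset$ and apply Lemma 8 repeatedly, with fresh randomness. Put $F_j=(1-1/k)W-w(M_j)$. Whatever the sign of $F_j$, Lemma 8 gives

$$\mathbb E[F_{j+1}\mid M_j]\le\Big(1-\frac1{32\rho^2}\Big)F_j .$$

After $j=\lceil32\rho^2\ln k\rceil$ steps, $\mathbb E F_j\le W/k$. ∎

The weight of this matching need not be concentrated, since one edge may carry most of $W$. As in Harris [4], we obtain high probability by following random sampling with a deterministic selection step.

We use Linial's theorem [15]: a graph of maximum degree $d$ can be properly colored with $O(d^2)$ colors in $O(\log^*n)$ deterministic rounds. Going through the color classes then gives a maximal independent set in $O(d^2+\log^*n)$ rounds.

**Lemma 10.** Given matchings $M_1,M_2$ and an integer $h\ge2$, one can deterministically compute a matching of weight at least $(1-1/h)\max\{w(M_1),w(M_2)\}$ in $O(h^3+h\log^*n)$ rounds.

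*Proof.* Let $U=M_1\cup M_2$. Leave its components with at most $10h$ edges unchanged. The other components are alternating paths and cycles.

On those components, compute a maximal set of vertices with pairwise $U$-distance greater than $2h$. This is a maximal independent set in a power of $U$ of degree at most $4h$, so it takes $O(h(h^2+\log^*n))$ rounds.

Each segment between consecutive chosen vertices has between $2h+1$ and $4h+1$ edges, so it contains at least $h$ edges of $M_2$. Each end of a path is within distance $2h$ of a chosen vertex. Delete a lightest $M_2$-edge from each segment between consecutive chosen vertices.

The remaining graph contains all of $M_1$ and at least a $1-1/h$ fraction of the weight of $M_2$. Its components have at most $10h$ edges. Output a maximum weight matching of each component. ∎

### Proof of Theorem 1

Take $k=\lceil8/\varepsilon\rceil$ in Proposition 9. The nonnegative variable $W-w(M)$ has expectation at most $\varepsilon W/4$. By Markov's inequality, $w(M)\ge(1-\varepsilon/2)W$ with probability at least $1/2$.

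Let $\ell=\lceil2\log_2\ln n\rceil$, and run $2^\ell\ge\ln^2n$ independent copies in parallel. With probability at least $1-2^{-\ln^2n}$, some copy has weight at least $(1-\varepsilon/2)W$.

Merge the copies along a binary tree of depth $\ell$, using Lemma 10 with $h=\lceil2\ell/\varepsilon\rceil$. The result keeps at least a $(1-1/h)^\ell\ge1-\varepsilon/2$ fraction of the weight of the best copy. On the event above, its weight is at least $(1-\varepsilon)W$.

Merging takes $O(\varepsilon^{-3}(\ln\ln n)^4)$ rounds, which is dominated by the time in Proposition 9. ∎

**Remark (dependence on the degree).** Suppose $\varepsilon$ is fixed and $\Delta\ge3$ is known. In Lemma 8, use Proposition 5 with $K=\lceil(\ln\Delta)^{1/4}\rceil$ and the second growth bound of Lemma 4, which is $O(\rho\ln\Delta)$. Proposition 9 then gives expected weight at least $(1-\varepsilon)W$ in $O(\log\Delta/\log\log\Delta)$ rounds. This matches the lower bound of [9]. The corresponding upper bound in [4] is $\tilde O(\log\Delta)$.

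## 4. Vertex cover below factor two

This section proves Theorem 2(1). Let $C$ be the cover (4) computed with $\eta=\delta$. In the stated range of $\delta$, computing it takes $O(T(n))$ rounds, and $T(n)\le\ln n/\ln(1/\delta)$.

For the analysis, fix a minimum weight cover $C^*$ and put

$$W=w(C^*),\qquad I=C\setminus C^*,\qquad J=C^*\setminus C.$$

By (5), $w(C)\le(2+4\delta)W$. No later step increases the weight of the cover, so we may assume

$$w(C)>(2-\delta)W. \tag{7}$$

In particular $W>0$. It suffices to reduce the weight by $5\delta W$.

### 4.1 A poor primal-dual cover almost contains an optimal one

**Lemma 11.** Under (7), $w(I)\ge W/2$ and $w(J)\le3\delta W$.

*Proof.* First, $w(I)\ge w(C)-W>(1-\delta)W\ge W/2$.

The set $I$ is independent, because it avoids $C^*$. Therefore $\sum_{v\in I}x(v)\le\sum_ex_e\le W$. Since $I\subseteq C$, (4) gives $w(I)\le W/(1-\delta)\le(1+2\delta)W$. Hence

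$$w(J)=W-w(C)+w(I)\le W-(2-\delta)W+(1+2\delta)W=3\delta W.\qquad∎$$

To *reoptimize* a cover $S$ on a vertex set $Q$ is to replace it by a lightest cover that agrees with $S$ outside $Q$. Ties are broken by a fixed local rule. The decrease in weight is the *saving*. This operation only needs information about $Q$ and its neighbors.

Call a family of vertex sets *separated* if its members are disjoint and no edge joins two different members. Each edge then meets at most one member. So we can reoptimize on all members simultaneously: the result is a cover, and the savings add.

The *interior* of $Q$ is $Q^\circ=\{v:B(v,1)\subseteq Q\}$.

**Lemma 12.** Under (7), reoptimizing $C$ on a separated family $\mathcal Q$ saves at least

$$\sum_{Q\in\mathcal Q}w(I\cap Q^\circ)-3\delta W.$$

*Proof.* Inside $Q$, one option is to remove $I\cap Q^\circ$ and add $J\cap Q$. Every neighbor of a removed vertex lies in $C^*\cap Q$, so it is either kept or added. This option is therefore a cover. Sum over $\mathcal Q$ and use $w(J)\le3\delta W$. ∎

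### 4.2 Random separated sets

We use the random radii of Linial and Saks [14]. Set

$$q=\delta^{1/8},\qquad p=\frac{q^4}2=\frac{\sqrt\delta}2,\qquad R=4+\left\lceil\frac{\ln(2n)}{\ln(1/q)}\right\rceil,\qquad D=2R+4 .$$

Both $R$ and $D$ are $O(\ln n/\ln(1/\delta))$.

Each node $c$ independently draws an integer $\sigma_c\ge0$ with $\Pr[\sigma_c\ge j]=q^j$. Each node $v$ joins the cluster $P_c$ of the smallest-identifier node $c$ with $\operatorname{dist}(c,v)\le\min\{\sigma_c,R\}$. Such a node exists, since $c=v$ qualifies.

Let $Q_c=P_c^\circ$. These sets form a separated family, and $Q_c\subseteq B(c,R)$. Call $v$ *padded* if $B(v,2)$ lies in a single cluster $P_c$. In that case $v\in Q_c^\circ$.

**Lemma 13.** Each vertex is padded with probability at least $p$. For vertices at pairwise distance greater than $D$, these events are mutually independent.

*Proof.* First consider the process without truncation at $R$. Let $c$ be the smallest-identifier node with $\sigma_c\ge\operatorname{dist}(c,v)-2$. No earlier node's ball meets $B(v,2)$. Conditioned on the identity of $c$, memorylessness gives $\sigma_c\ge\operatorname{dist}(c,v)+2$ with probability at least $q^4$. In that case $v$ is padded.

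Truncation changes some radius with probability at most $nq^R\le q^4/2$. This proves the first claim.

In the truncated process, whether $v$ is padded depends only on the radii drawn in $B(v,R+2)$. These balls are disjoint for vertices at distance greater than $D$. ∎

**Lemma 14.** Let $k\ge1$ be an integer. Let $\mu$ be a fixed probability distribution on $V$ with $\mu(B(v,D))\le1/(2k)$ for every $v$. Then the set $Y$ of padded vertices satisfies

$$\Pr[\mu(Y)\le p/4]\le e^{-pk/2}.$$

*Proof.* Independently of the radii, draw $v_1,\dots,v_k$ in turn. The vertex $v_i$ has distribution $\mu$ conditioned on avoiding $\bigcup_{j<i}B(v_j,D)$. Each conditioning event has $\mu$-measure at least $1/2$.

Let $F$ be the event that no $v_i$ is padded. By Lemma 13, $\Pr[F]\le(1-p)^k$.

Now fix any radii for which $\mu(Y)\le p/4$. Given the earlier samples, each $v_i$ lies in $Y$ with probability at most $p/2$. So $F$ has conditional probability at least $(1-p/2)^k$. It follows that

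$$\Pr[\mu(Y)\le p/4]\le\Big(\frac{1-p}{1-p/2}\Big)^k\le(1-p/2)^k\le e^{-pk/2}.\qquad∎$$

### 4.3 The algorithm

Starting from $C$, perform three steps. The last two handle the case in which one ball carries too much weight for Lemma 14 to apply.

1. Reoptimize $C$ on the family $\{Q_c\}$, obtaining $C_1$.
2. Each node $v$ computes the saving $g(v)$ that reoptimizing the **original** cover $C$ on $B(v,D+1)$ would give. It becomes a *leader* if $(g(v),\mathrm{ID}(v))$ is lexicographically largest in $B(v,4D+1)$.
3. Reoptimize $C_1$ on the balls $B(v,2D)$ of all leaders $v$. Output the result $C_2$.

Distinct leaders are at distance at least $4D+2$, so the balls in Step 3 are separated. All steps take $O(D)$ rounds. The output is always a cover, and $w(C_2)\le w(C_1)\le w(C)$.

**Lemma 15.** For every outcome of the radii, $w(C_2)\le w(C)-\max_vg(v)$.

*Proof.* Let $z$ maximize $(g(z),\mathrm{ID}(z))$ over all nodes. Then $z$ is a leader.

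Consider the family consisting of $B(z,D+1)$ and all sets $Q_c$ disjoint from $B(z,D+2)$. This family is separated. Reoptimizing $C$ on it gives a cover $C'$ with $w(C')\le w(C)-g(z)$.

Any omitted $Q_c$ meets $B(z,D+2)$, and its vertices are within distance $2R$ of one another. It therefore lies in $B(z,2D)$. So $C'$ agrees with $C_1$ outside $B(z,2D)$.

In Step 3, the ball of $z$ thus saves at least $w(C_1)-w(C')$. The other balls have nonnegative savings. Hence $w(C_2)\le w(C')$. ∎

### Proof of Theorem 2(1)

*Expectation.* By Lemmas 11–13, the expected saving in Step 1 is at least

$$p\,w(I)-3\delta W\ge\Big(\frac{\sqrt\delta}4-3\delta\Big)W\ge5\delta W,$$

where the last inequality uses $\delta\le2^{-10}$.

*High probability.* Assume $\delta\le(\ln n)^{-4}$. There are two cases, and which one holds does not depend on the radii.

**Case 1: some $v$ has $w(I\cap B(v,D))\ge8\delta W$.** The interior of $B(v,D+1)$ contains $B(v,D)$. Lemma 12 gives $g(v)\ge5\delta W$. By Lemma 15, the algorithm saves at least $5\delta W$ with certainty.

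**Case 2: there is no such $v$.** Define $\mu(S)=w(I\cap S)/w(I)$. By Lemma 11, every ball of radius $D$ has measure at most $16\delta$. Apply Lemma 14 with $k=\lfloor1/(32\delta)\rfloor\ge1/(64\delta)$. Except with probability

$$e^{-pk/2}\le e^{-1/(256\sqrt\delta)}\le e^{-(\ln n)^2/256},$$

the padded vertices of $I$ have weight at least $p\,w(I)/4\ge\sqrt\delta\,W/16$. For large $n$, this is at least $8\delta W$. By Lemma 12, Step 1 then saves at least $5\delta W$.

A saving of $5\delta W$ gives $w(C_2)\le(2+4\delta)W-5\delta W=(2-\delta)W$. ∎

## 5. The lower bound

We prove Theorem 2(2) by comparing a high-girth graph of Erdős [16] with its bipartite double cover. Related arguments for independent set and vertex cover appear in [5, 17].

**The graph.** Set

$$N=\lfloor n/2\rfloor,\qquad d=\delta^{-2},\qquad \ell=\left\lfloor\frac{\ln(N/8)}{\ln d}\right\rfloor=\Omega\!\left(\frac{\ln n}{\ln(1/\delta)}\right).$$

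Take a random graph on $N$ vertices with edge probability $d/N$. The expected number of cycles of length at most $\ell$ is at most $\sum_{j=3}^{\ell}d^j/(2j)\le d^\ell\le N/8$. So with probability at least $3/4$ there are at most $N/2$ such cycles.

Let $a=\lceil\delta N/8\rceil$. For large $n$ we have $a-1\ge\delta N/16$. The probability that there is an independent set of size $a$ is at most

$$\binom Na e^{-(d/N)\binom a2}\le\Big(\frac{8e}\delta\,e^{-1/(32\delta)}\Big)^a<\frac12,$$

using $\delta\le2^{-10}$.

Choose a graph with at most $N/2$ short cycles and no independent set of size $a$. Delete one vertex from each short cycle. The resulting graph $H$ has $m\ge N/2$ vertices and girth greater than $\ell$. Its independence number is less than $\delta N/8\le\delta m/4$.

**Two indistinguishable inputs.** Let $G_0$ consist of two disjoint copies of $H$. Let $G_1$ be the bipartite double cover of $H$: its vertices are $V(H)\times\{0,1\}$, and $(u,0)$ is adjacent to $(v,1)$ whenever $uv\in E(H)$. Pad both graphs to $n$ vertices with isolated vertices.

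Every vertex cover of $G_0$ contains at least $(2-\delta/2)m$ of the $2m$ non-padding vertices. In contrast, $G_1$ has a cover of size $m$.

Give both graphs uniformly random distinct identifiers from $\{1,\dots,n\}$, and port numbers inherited from $H$. Consider a $t$-round algorithm with $2t+3\le\ell$. For $v\in V(H)$, the radius-$(t+1)$ ball around either copy of $v$, in either graph, is the same tree. The identifiers on it have the same distribution. Hence the expected number $S$ of non-padding vertices that the algorithm selects is the same in $G_0$ and $G_1$.

Suppose the algorithm outputs a $(2-\delta)$-approximate cover with probability at least $1-1/n$. Its guarantees on $G_0$ and $G_1$ give, respectively,

$$S\ge(2-\delta/2)m-1\qquad\text{and}\qquad S\le(2-\delta)m+1.$$

The same inequalities hold if it always outputs a cover and has expected ratio $2-\delta$. They contradict each other, because $\delta m>4$ for large $n$. Therefore $t>(\ell-3)/2=\Omega(\ln n/\ln(1/\delta))$. ∎

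**A consequence.** Khoury and Schild [10] proved that finding a maximal independent set with constant success probability requires $\Omega(\log n/\log\log n)$ rounds. The complements of maximal independent sets are exactly the inclusion-minimal vertex covers. By Theorem 2, finding a cover with approximation ratio below 2 is therefore asymptotically faster than finding an inclusion-minimal one.
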